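# The interchange process mixes as fast as independent particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any inequality between the Laplacians of two weighted graphs lifts, up to a universal constant, to their interchange processes. The reason is that for every vector $f$ in every representation of the symmetric group, $(x,y)\mapsto\|f-\tau_{xy}f\|$ is a Euclidean distance up to a universal factor. We deduce Oliveira's conjectures: on every weighted graph and for every $k$, the $k$-particle interchange and exclusion processes mix as fast as $k$ independent walks, up to a universal constant. We also prove cutoff for the exclusion process at positive density on every sequence of vertex-transitive graphs, and cutoff for the interchange process on a class that contains all tori and the hypercube.

## 1. Introduction

Let $V$ be a set of $n\ge2$ vertices with weights $w_{xy}=w_{yx}\ge0$. Let $\tau_{xy}\in\mathrm{Sym}(V)$ be the transposition of $x$ and $y$, with $\tau_{xx}=1$. Put
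$$L_wg(x)=\sum_y w_{xy}\,(g(x)-g(y)),\qquad \Delta_w=\sum_{\{x,y\}}w_{xy}(1-\tau_{xy}).$$
We usually drop the subscript $w$. An inequality between elements of the group algebra means an inequality of quadratic forms in every finite-dimensional orthogonal representation.

Except in Theorem 1, the graph is connected. Write $P_t=e^{-tL}$, let $\gamma$ be the spectral gap of $L$, and set
$$t_{\rm rel}=1/\gamma,\qquad t_\infty=\min\{t\ge0:\max_{x,y}P_t(x,y)\le 2/n\}.$$

Let $\Omega_k$ be the set of $k$-tuples of distinct vertices. On functions on $\Omega_k$, the operator $-\Delta$ generates the *interchange process* $\mathrm{IP}(k)$. On functions on $k$-subsets it generates the *exclusion process* $\mathrm{EX}(k)$. Let $\mathrm{RW}(k)$ denote $k$ independent walks, and $\mathrm{RW}=\mathrm{RW}(1)$. We write $T_X(\varepsilon)$ for the worst-case total variation mixing time of a process $X$, and $d_k(t)$ for the worst-case distance to equilibrium of $\mathrm{IP}(k)$.

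### Previous results

Caputo, Liggett and Richthammer [5] proved that all these processes have spectral gap $\gamma$. Oliveira [15] proved $T_{\mathrm{EX}(k)}(\varepsilon)\le C\,T_{\rm RW}(1/4)\log(n/\varepsilon)$. He asked whether
$$T_{\mathrm{EX}(k)}(\varepsilon)\le C\,T_{\rm RW}(\varepsilon/k)\qquad\text{and}\qquad T_{\mathrm{IP}(n)}(\varepsilon)\le C\,T_{\rm RW}(\varepsilon/n)\tag{1}$$
hold with a universal constant $C$.

Hermon and Pymar [10] came within a factor $\log\log n$ of $t_{\rm rel}\log n$ for exclusion on regular graphs. Alon and Kozma [2] compared $\Delta$ with the complete graph, at a cost governed by the mixing time of the walk. Hermon and Salez [11] proved the second bound in (1) for high-dimensional products, and conjectured that the cost of the comparison is always $O(t_{\rm rel})$.

To our knowledge, the best general bounds in terms of $t_{\rm rel}$ are those of Alon [1], who builds on Hermon, Kozma and Salez [9]:
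$$T_{\mathrm{EX}(k)}(1/4)\le C\,t_{\rm rel}\log n,\qquad T_{\mathrm{IP}(n)}(1/4)\le C\,t_{\rm rel}\log^2 n .$$
The conjectured bound $Ct_{\rm rel}\log n$ for $\mathrm{IP}(n)$ is obtained in [1] only under a further conjecture.

Cutoff for exclusion is known on tori of fixed dimension [6, 9]. More generally, [9] proves it when $n\max_xP_{ut_{\rm rel}}(x,x)$ stays bounded for each $u>0$, and leaves expanders and the hypercube open. Cutoff for $\mathrm{IP}(n)$ is known in special geometries, among them the complete graph [8], the path [12, 18] and the cycle [7].

### New results

**Theorem 1 (comparison).** *Let $w,w'$ be any nonnegative weights on $V$. If $L_{w'}\le L_w$, then $\Delta_{w'}\le400\,\Delta_w$.*

The case of constant $w'$ is the conjecture of Hermon and Salez.

**Theorem 2 (Oliveira's conjectures).** *For every connected weighted graph, every $1\le k\le n$ and all $s,t\ge0$,*
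$$d_k(s+t)\le 2k\big(d_1(s)+e^{-\gamma t/800}\big).\tag{2}$$
*Consequently, for $0<\varepsilon\le1/4$,*
$$T_{\mathrm{EX}(k)}(\varepsilon)\le T_{\mathrm{IP}(k)}(\varepsilon)\le10^4\,T_{\mathrm{RW}(k)}(\varepsilon).$$

Since $T_{\mathrm{RW}(k)}(\varepsilon)\le T_{\rm RW}(\varepsilon/k)\le2t_{\rm rel}\log(n/\varepsilon)$, this proves both bounds in (1).

The *level* of a partition $\lambda$ of $n$ is $n-\lambda_1$. Let $\gamma_j$ be the smallest eigenvalue of $\Delta$ on the irreducible representations of level $j$. Thus $\gamma_1=\gamma$.

**Theorem 3 (higher spectral gaps).**

(a) *For all $1\le j\le n-1$, $\gamma_j\ge j\gamma/800$.*

(b) *For each $\alpha\in(0,1)$ there is $\delta\in(0,1)$, independent of the graph, such that $\gamma_j\ge(1-\alpha)j\gamma$ for $1\le j\le\delta n$.*

A bound $\gamma_j\ge cj\gamma$ for $j\le n/2$ is in [1]. The analogue of (b) for exclusion is in [9], under the heat kernel hypothesis above.

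**Theorem 4 (cutoff).** *Consider connected weighted graphs with $n\to\infty$ and $k=k_n$, and fix $\varepsilon\in(0,1)$.*

(a) *Always $T_{\mathrm{EX}(k)}(\varepsilon)\le(\frac12+o(1))\,t_{\rm rel}\log n$. Equality holds if the weighted graphs are vertex-transitive and $\min(k,n-k)=n^{1-o(1)}$.*

(b) *If $k\to\infty$ and $t_\infty=o(t_{\rm rel}\log k)$, then*
$$T_{\mathrm{IP}(k)}(\varepsilon)=(\tfrac12+o(1))\,t_{\rm rel}\log k .$$
*The case $k=n$ is allowed. The same formula holds for $\mathrm{EX}(k)$ if $k\le n/2$.*

*The upper bounds also hold in $L^2$.*

Every graph has $t_\infty\le t_{\rm rel}\log n$. So for $k=n$, part (b) asks only that $t_\infty$ be of smaller order than this bound. It covers all the graphs treated in [9].

On $(\mathbb Z/m\mathbb Z)^d$, Fourier expansion gives $nP_t(x,y)\le(1+2\sum_{i\ge1}e^{-ci^2\gamma t})^d$, so $t_\infty=O(t_{\rm rel}\log 2d)$. Hence $\mathrm{IP}(n)$ has cutoff whenever $m^d\to\infty$. With unit edge rates, the cutoff time is
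$$\frac{d\,m^2\log m}{8\pi^2}\ \text{ if }m\to\infty,\qquad\qquad \frac{d\log 2}{4}\ \text{ on the hypercube }\{0,1\}^d .$$

## 2. Standard facts

The norm $\|\cdot\|$ is Euclidean, with counting measure for functions. The norm $\|\cdot\|_\pi$ uses the uniform probability measure, and densities are taken with respect to that measure.

**(F1) Representations** [16, 8]. The irreducible representations $S^\lambda$ of $S_n$ are real, and $\dim S^\lambda$ is the number of standard tableaux of shape $\lambda$. The subspace fixed by $S_{n-r}$ has dimension equal to the number of those tableaux with $1,\dots,n-r$ in the first row. In particular, $S^\lambda$ occurs in the functions on $\Omega_k$ exactly when its level is at most $k$. For $k\le n/2$, the functions on $k$-subsets form $\bigoplus_{j\le k}S^{(n-j,j)}$, and $\dim S^{(n-j,j)}\le\binom nj$. The sum of all transpositions acts on $S^\lambda$ as the scalar $\sum_i\sum_{l\le\lambda_i}(l-i)$.

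We write $h=\sum_jh^{(j)}$ for the orthogonal decomposition of a vector by level. The operator $\Delta$ preserves it.

**(F2) Negative correlation** [14, Chapter VIII, Theorem 1.1 and Proposition 1.7]. If $\eta_t$ is an exclusion process with a deterministic initial set, then for all $Y\subseteq V$,
$$\mathbb P(Y\subseteq\eta_t)\le\prod_{y\in Y}\mathbb P(y\in\eta_t).$$

**(F3) The octopus inequality** [5]. For $o\in V$ and numbers $c_y\ge0$ indexed by $y\ne o$,
$$\sum_{\{y,z\}}c_yc_z(1-\tau_{yz})\le\Big(\sum_yc_y\Big)\sum_yc_y(1-\tau_{oy}).$$
We use two known consequences, and only in Sections 6 and 7.

First, eliminate the vertices outside a nonempty set $U$ one at a time by the star–mesh transformation. This gives weights $w^U$ on $U$ with
$$\langle g,L_{w^U}g\rangle=\min_{G|_U=g}\langle G,L_wG\rangle,\qquad\Delta_{w^U}\le\Delta_w.\tag{3}$$

Second, using the entries of $P_s$ as weights, one has [9, Proposition 3]
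$$\Delta_{P_s}\le s\,\Delta_w.\tag{4}$$
Indeed, for a symmetric stochastic matrix $Q$, taking $c_y=Q(o,y)$ and summing over $o$ gives $\Delta_{Q^2}\le2\Delta_Q$. Iterate this $m$ times from $Q=I-2^{-m}sL$ and let $m\to\infty$.

## 3. The transposition distance is almost Euclidean

**Proposition 5.** *Let $f$ be a vector in an orthogonal representation $\mathcal H$ of $\mathrm{Sym}(V)$, and let $D(x,y)=\|f-\tau_{xy}f\|$. There is a map $\Phi$ from $V$ to a Euclidean space such that*
$$\tfrac1{49}D(x,y)^2\le\|\Phi(x)-\Phi(y)\|^2\le8D(x,y)^2\qquad(x,y\in V).$$

The idea is to fix a set $B$ of reference vertices and record how $f$ looks to the permutations of $B\cup\{x\}$. In the language of quantum information, we map $x$ to the square root of a reduced density matrix.

For a linear map $X$, put $|X|=(X^*X)^{1/2}$. We need the Araki–Yamagami inequality [3]:
$$\big\||X|-|Y|\big\|_{\rm HS}\le\sqrt2\,\|X-Y\|_{\rm HS}.\tag{5}$$
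Here is the proof. Suppose first that $X,Y$ are symmetric, with orthonormal eigenvectors $u_i,v_j$ and eigenvalues $x_i,y_j$. Then
$$\big\||X|-|Y|\big\|_{\rm HS}^2=\sum_{i,j}(|x_i|-|y_j|)^2\langle u_i,v_j\rangle^2\le\|X-Y\|_{\rm HS}^2 .$$
In general, apply this to $\left(\begin{smallmatrix}0&X^*\\X&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&Y^*\\Y&0\end{smallmatrix}\right)$.

**Proof of Proposition 5.** For distinct $x,y,z$ we have $\tau_{zy}=\tau_{xz}\tau_{xy}\tau_{xz}$. Hence
$$D(z,y)\le D(x,y)+2D(x,z).\tag{6}$$
This also holds when two of the points coincide.

*Step 1: reference vertices.* Let $r(x)=\min_{y\ne x}D(x,y)$. List the unordered pairs in nondecreasing order of $D$, and let $\{x,x'\}$ be the first pair containing $x$. These pairs form a forest, because the last pair on a cycle is not first for either endpoint. Two-colour the forest to get a partition $V=A\sqcup B$. For each $x$, write $\{x,x'\}=\{a(x),b(x)\}$ with $a(x)\in A$ and $b(x)\in B$. Then
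$$D(a(x),b(x))=r(x),\qquad D(x,a(x))\le r(x),\qquad D(x,b(x))\le r(x).\tag{7}$$

*Step 2: embedding $A$.* Fix $o\in A$, and let $K=\mathrm{Sym}(B\cup\{o\})$. For $v\in\mathcal H$ define
$$Y_v:\mathbb R^K\to\mathcal H,\qquad Y_v\delta_g=|K|^{-1/2}gv .$$
The map $v\mapsto Y_v$ is linear, and $\|Y_v\|_{\rm HS}=\|v\|$. Every $q\in\mathrm{Sym}(A\setminus\{o\})$ commutes with $K$. So $Y_{qv}=qY_v$, and $|Y_{qv}|=|Y_v|$.

For $a\in A$, choose $p\in\mathrm{Sym}(A)$ with $p(a)=o$, and put
$$\xi_a=|Y_{pf}|.$$
Two choices of $p$ differ by left multiplication by an element of $\mathrm{Sym}(A\setminus\{o\})$. So $\xi_a$ does not depend on the choice. If $p$ is a valid choice for $a$, then $p\tau_{a\tilde a}$ is a valid choice for $\tilde a\in A$. By (5),
$$\|\xi_a-\xi_{\tilde a}\|_{\rm HS}\le\sqrt2\,\|pf-p\tau_{a\tilde a}f\|=\sqrt2\,D(a,\tilde a).\tag{8}$$

For $b\in B$, define the orthogonal map $R_b\delta_g=\delta_{g\tau_{ob}}$ on $\mathbb R^K$. We have $Y_v(I-R_b)=Y_{v-\tau_{ob}v}$ and $p^{-1}\tau_{ob}p=\tau_{ab}$. Therefore
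$$\|\xi_a(I-R_b)\|_{\rm HS}=\|Y_{pf}(I-R_b)\|_{\rm HS}=\|pf-\tau_{ob}pf\|=D(a,b).$$
Since $I-R_b$ has operator norm at most $2$,
$$|D(a,b)-D(\tilde a,b)|\le2\|\xi_a-\xi_{\tilde a}\|_{\rm HS}.\tag{9}$$

*Step 3: embedding $V$.* Let $(e_x)_{x\in V}$ be orthonormal, and set
$$\Phi(x)=\big(\tfrac13\xi_{a(x)},\ r(x)e_x\big).$$
Fix $x\ne y$ and write $Z=\|\xi_{a(x)}-\xi_{a(y)}\|_{\rm HS}$. Then $\|\Phi(x)-\Phi(y)\|^2=Z^2/9+r(x)^2+r(y)^2$.

Both $r(x)$ and $r(y)$ are at most $D(x,y)$. So (6) and (7) give $D(a(x),a(y))\le5D(x,y)$. By (8), the upper bound holds with constant $50/9+2<8$.

For the lower bound, use (6), (7), (9) and Cauchy–Schwarz:
$$
\begin{aligned}
D(x,y)&\le D(b(x),a(y))+2r(x)+2r(y)\\
&\le2Z+3r(x)+2r(y)\le7\,\|\Phi(x)-\Phi(y)\|.\qquad\blacksquare
\end{aligned}
$$

**Proof of Theorem 1.** We have $\langle f,\Delta_wf\rangle=\frac12\sum_{\{x,y\}}w_{xy}D(x,y)^2$. Applying $L_{w'}\le L_w$ to each coordinate of $\Phi$ gives
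$$
\begin{aligned}
\sum w'_{xy}D(x,y)^2&\le49\sum w'_{xy}\|\Phi(x)-\Phi(y)\|^2\\
&\le49\sum w_{xy}\|\Phi(x)-\Phi(y)\|^2\le392\sum w_{xy}D(x,y)^2.\qquad\blacksquare
\end{aligned}
$$

*Remark.* The constant cannot be smaller than $2$. Let $w'$ be the matching $\{12,34\}$ and $w$ the complementary four-cycle. The form of $L_w-L_{w'}$ is $(g_1+g_2-g_3-g_4)^2\ge0$. But $S^{(2,2)}$ contains a vector on which $\Delta_{w'}=4$ and $\Delta_w=2$.

**Proof of Theorem 3(a).** The constant weights $w'=\gamma/n$ satisfy $L_{w'}\le L_w$. By (F1), the sum of all transpositions acts on $S^\lambda$ as a scalar that is at most $\sum_i\binom{\lambda_i}2\le n(\lambda_1-1)/2$. So $\Delta_{w'}\ge\gamma(n-\lambda_1)/2$ on $S^\lambda$. Apply Theorem 1. ∎

## 4. Levels are controlled by marginals

For a function $h$ on $\Omega_k$ and $I\subseteq[k]$, let $h_I$ be its conditional expectation given the coordinates in $I$, under the uniform measure. If $h$ is a density, then $h_I$ is the density of the corresponding marginal. The next lemma replaces the usual noise operator estimate on product spaces.

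**Lemma 6.** *If $h\ge0$ and $0<\theta\le1$, then*
$$\sum_{j\ge1}\theta^j\|h^{(j)}\|_\pi^2\le\sum_{\emptyset\ne I\subseteq[k]}\theta^{|I|}\|h_I\|_\pi^2 .$$

**Proof.** Regard $h$ as a function of a uniform bijection $\sigma:[n]\to V$. This preserves norms and levels. Under $\mathrm{Sym}(V)\times S_n$, the functions on bijections decompose as $\bigoplus_\lambda S^\lambda\otimes S^\lambda$.

For $J\subseteq[n]$, let $E_J$ be conditional expectation given $\sigma|_J$. It averages over permutations of the labels outside $J$. The operator
$$\mathcal M=\sum_{J\subseteq[n]}\theta^{|J|}(1-\theta)^{n-|J|}E_J$$
is central in the group algebra of $S_n$. So it acts on $S^\lambda\otimes S^\lambda$ as a scalar $m_\lambda$. We bound $\langle h,\mathcal Mh\rangle_\pi$ from both sides.

*Lower bound.* Let $\lambda$ have level $j$. Taking traces and using (F1),
$$m_\lambda=\sum_r\binom nr\theta^r(1-\theta)^{n-r}p_r .$$
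Here $p_r$ is the proportion of standard tableaux whose entries below the first row all lie in $N_r=\{n-r+1,\dots,n\}$.

For a $j$-set $S\subseteq[n]$, let $c(S)$ count the standard tableaux whose entries below the first row form $S$. Replacing an element of $S$ by a larger number outside $S$ cannot decrease $c(S)$. To see this, keep the relative order of the lower entries and sort the first row. The lower entries weakly increase and the first-row entries weakly decrease, so the tableau stays standard.

Let $r\ge j$. Take a uniform $j$-subset of $[n]$, and replace its elements outside $N_r$ by uniformly chosen unused elements of $N_r$. The result is a uniform $j$-subset of $N_r$. So the average of $c$ over $j$-subsets of $N_r$ is at least its overall average. This says that $p_r\ge\binom rj/\binom nj$, which is also true for $r<j$. Summing over $r$ gives $m_\lambda\ge\theta^j$. Thus
$$\langle h,\mathcal Mh\rangle_\pi\ge\sum_{j\ge0}\theta^j\|h^{(j)}\|_\pi^2.$$

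*Upper bound.* Given $J$, put $I=J\cap[k]$, $i=|I|$ and $s=|J\setminus[k]|$. Given $\sigma|_I$, the restriction $\sigma|_{J\setminus[k]}$ is a uniform injection into a set of size $n-i$. Given $\sigma|_{[k]}$, it is a uniform injection into a subset of size $n-k$. Since $h\ge0$, Bayes' rule gives
$$E_Jh\le\frac{\binom{n-i}s}{\binom{n-k}s}\,h_I .$$
For given $I$ and $s$ there are $\binom{n-k}s$ sets $J$. Also $\langle h,h_I\rangle_\pi=\|h_I\|_\pi^2$. Therefore
$$\langle h,\mathcal Mh\rangle_\pi\le\sum_{I\subseteq[k]}\theta^{i}\|h_I\|_\pi^2\sum_{s=0}^{n-k}\binom{n-i}s\theta^s(1-\theta)^{n-i-s}\le\sum_{I\subseteq[k]}\theta^{|I|}\|h_I\|_\pi^2 .$$
The terms $j=0$ and $I=\emptyset$ both equal $(\mathbb E_\pi h)^2$, and cancel. ∎

## 5. Proof of Theorem 2

Start $\mathrm{IP}(k)$ at $(x_1,\dots,x_k)$. Let $X_s$ be its state at time $s$, and $\eta_s$ the occupied set. Put
$$p(y)=\mathbb P(y\in\eta_s)=\sum_iP_s(x_i,y),\qquad U=\{y:p(y)\le2k/n\}.$$
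Let $h$ be the density of the subprobability measure $\mathbb P(X_s\in\cdot\,,\ \eta_s\subseteq U)$, and let $m$ be its mass. Then
$$1-m\le\sum_{y\notin U}p(y)\le2\sum_y\big(p(y)-k/n\big)_+\le2k\,d_1(s).$$

By (F2), any $i$ given sites of $U$ are all occupied with probability at most $(2k/n)^i$. So $h_I\le(2k)^{|I|}$. Since $h_I$ has mean at most $1$, also $\|h_I\|_\pi^2\le(2k)^{|I|}$.

Set $\theta=e^{-\gamma t/400}$. We may assume $2k^2\theta\le1$, since otherwise (2) is trivial. By Theorem 3(a) and Lemma 6,
$$\|e^{-t\Delta}h-m\|_\pi^2\le\sum_{j\ge1}\theta^j\|h^{(j)}\|_\pi^2\le(1+2k\theta)^k-1\le4k^2\theta .$$
So the total variation distance at time $s+t$ is at most $1-m+k\sqrt\theta$. This proves (2).

The quantity $2d_1(s)$ is the $\ell^\infty$ operator norm of $P_s$ minus the projection onto constants. It is therefore submultiplicative, and at least $e^{-\gamma s}$. Taking $t=800s$ in (2) gives
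$$d_k(801s)\le6k\,d_1(s).\tag{10}$$

Now let $s=T_{\mathrm{RW}(k)}(\varepsilon)$ and $d=d_1(s)$, so that $d\le\varepsilon\le1/4$. Choose a vertex $x$ and a set $S$ with $P_s(x,S)-|S|/n=d$. Start all $k$ independent walkers at $x$, and count those in $S$. The count has variance at most $k/4$, both at time $s$ and in equilibrium, and the two means differ by $kd$. Chebyshev's inequality gives $\frac14\ge1-\frac2{kd^2}$, that is,
$$kd^2\le8/3.\tag{11}$$
Hence
$$d_1(9s)\le\tfrac12(2d)^9\le d^3/16\le\varepsilon/(6k).$$
By (10), $T_{\mathrm{IP}(k)}(\varepsilon)\le7209\,s$. Finally, $\mathrm{EX}(k)$ is a projection of $\mathrm{IP}(k)$. ∎

## 6. The sharp gap: proof of Theorem 3(b)

As in [9, 1], we replace $w$ by a heat kernel and compare with independent particles. The comparison has an error term coming from nearby particles, and on a general graph this term is not small. We cancel it with a gain that comes from the vanishing of the function at occupied sites. The gain is extracted by a weighted Schur test and a logarithmic cutoff.

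**Constants.** Rescale time so that $\gamma=1$. Put
$$Q=P_\alpha,\qquad\beta=e^{-\alpha},\qquad\kappa=\alpha^2/8,\qquad b=\beta+\kappa<1,\qquad\Gamma=1+1/\kappa .$$
Choose $a\in(0,1/e)$, then an integer $M\ge2$, then $\delta>0$, so that
$$\frac2{\log(1/a)}+2a\sqrt\Gamma\le\kappa,\qquad\frac{2(\beta/b)^M}{a^2}\le\kappa,\qquad\frac{(M+2)b^{-M}\delta}{a^2}\le\kappa.\tag{12}$$
These choices depend only on $\alpha$. The matrix $Q$ is symmetric, stochastic and positive semidefinite. For $m\ge0$ it satisfies
$$\langle g,Q^mg\rangle\le\beta^m\|g\|^2+\frac1n\Big(\sum_xg(x)\Big)^2.\tag{13}$$

**Step 1: sections.** The case $j=1$ is trivial, so let $2\le j\le\delta n$. By (F1), it suffices to bound $\langle f,\Delta f\rangle$ from below for a function $f$ on $\Omega_j$ of level $j$ with $\|f\|=1$.

A *section* $g$ of $f$ is obtained by choosing one coordinate to vary and fixing the other $j-1$. Let $\zeta$ be the set of the fixed positions, and extend $g$ by zero on $\zeta$. Every section has $\sum_xg(x)=0$. Indeed, summing out a coordinate is an equivariant map into the functions on $\Omega_{j-1}$, which have no component of level $j$.

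Write $\sum_g$ for the sum over all sections, and $\eta$ for the set of entries of $\mathbf x\in\Omega_j$. For any function $\psi$,
$$\sum_g\sum_xg(x)^2\psi(x,\zeta)=\sum_{\mathbf x}f(\mathbf x)^2\sum_{x\in\eta}\psi(x,\eta\setminus x).\tag{14}$$
Discarding the swaps of two occupied sites, we get
$$
\begin{aligned}
\langle f,\Delta_Qf\rangle&\ge\sum_g\frac12\sum_{x,y\notin\zeta}Q(x,y)(g(x)-g(y))^2\\
&=j-\sum_g\langle g,Qg\rangle-\sum_{\mathbf x}f(\mathbf x)^2W(\eta),
\end{aligned}\tag{15}
$$
where $W(\eta)=\sum_{x\in\eta}\sum_{z\in\eta\setminus x}Q(x,z)$.

**Step 2: test functions.** Let $G=\sum_{m=0}^{M-1}(Q/b)^m$. It is positive semidefinite, and $G\ge Q$ entrywise. By (12), (13) and $1/n\le\delta$, we have $1\le G(z,z)\le\Gamma$. Define
$$v_\zeta(x)=\sum_{z\in\zeta}\frac{G(x,z)}{\sqrt{G(z,z)}},\qquad e_\zeta=(Q/b)^M\mathbf 1_\zeta .$$
These facts and the identity $QG=b\,(G-I+(Q/b)^M)$ give
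$$Qv_\zeta\le b\,v_\zeta+e_\zeta,\qquad Q\mathbf 1_\zeta\le\sqrt\Gamma\,v_\zeta,\qquad\sum_xv_\zeta(x)\le Mb^{-M}\delta n.\tag{16}$$
The gain will be
$$F_\zeta(x)=\mathbf 1_{\{v_\zeta(x)>a\}}\sum_{z\in\zeta}Q(x,z)\frac{v_\zeta(z)}{v_\zeta(x)} .$$

We claim that every $j$-set $\eta$ satisfies
$$W(\eta)\le\sum_{x\in\eta}F_{\eta\setminus x}(x)+2a\sqrt\Gamma\,j.\tag{17}$$
Call $x\in\eta$ *crowded* if $v_{\eta\setminus x}(x)>a$. By the second bound in (16), the pairs containing an uncrowded point contribute at most $2a\sqrt\Gamma j$ to $W(\eta)$.

For distinct $x,z\in\eta$, positive semidefiniteness of $G$ gives
$$v_{\eta\setminus x}(z)-v_{\eta\setminus z}(z)=\sqrt{G(z,z)}-\frac{G(z,x)}{\sqrt{G(x,x)}}\ge0 .$$
The same holds with $x$ and $z$ exchanged. So the two ratios
$$\frac{v_{\eta\setminus x}(z)}{v_{\eta\setminus x}(x)}\qquad\text{and}\qquad\frac{v_{\eta\setminus z}(x)}{v_{\eta\setminus z}(z)}$$
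have product at least $1$, and hence sum at least $2$. A pair of crowded points therefore contributes at least $2Q(x,z)$ to the sum in (17). This proves the claim.

**Step 3: one section.** Fix a section $g$, and drop the subscript $\zeta$. Choose a random threshold $\vartheta\in[a^2,a]$ with $\log\vartheta$ uniform. Put $U=\{v>\vartheta\}$, $g_1=g\mathbf 1_U$ and $g_0=g-g_1$. We bound the three terms of $\langle g,Qg\rangle$.

By (16), $|U|/n\le Mb^{-M}\delta/a^2$. Since $\sum g_0=-\sum g_1$, Cauchy–Schwarz and (13) give
$$\langle g_0,Qg_0\rangle\le b\|g_0\|^2+\frac{Mb^{-M}\delta}{a^2}\|g\|^2 .$$

On $U\setminus\zeta$, use $2|g(x)g(y)|\le g(x)^2\frac{v(y)}{v(x)}+g(y)^2\frac{v(x)}{v(y)}$. Since $g$ vanishes on $\zeta$ and $\{v>a\}\subseteq U$,
$$
\begin{aligned}
\langle g_1,Qg_1\rangle&\le\sum_{x\in U}g(x)^2\sum_{y\notin\zeta}Q(x,y)\frac{v(y)}{v(x)}\\
&\le b\|g_1\|^2+\sum_xg(x)^2\Big(\frac{e(x)}{a^2}-F(x)\Big).
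\end{aligned}
$$

For the cross term, put $\ell=\log(1/a)\ge1$ and $\tilde v=\max(v,a^2)$. Then
$$\mathbb P(x\notin U,\ y\in U)\le\frac1\ell\log_+\frac{v(y)}{\tilde v(x)}\le\frac1\ell\sqrt{\frac{v(y)}{\tilde v(x)}} .$$
By (16) again,
$$2\,\mathbb E\langle g_0,Qg_1\rangle\le\frac1\ell\sum_{x,y}Q(x,y)\Big(g(y)^2+g(x)^2\frac{v(y)}{\tilde v(x)}\Big)\le\sum_xg(x)^2\Big(\frac2\ell+\frac{e(x)}{a^2}\Big).$$

Adding the three bounds and averaging over $\vartheta$,
$$\langle g,Qg\rangle\le\sum_xg(x)^2\Big(b+\frac2\ell+\frac{Mb^{-M}\delta}{a^2}+\frac{2e_\zeta(x)}{a^2}-F_\zeta(x)\Big).\tag{18}$$

**Step 4: summation.** By (13), every $j$-set $\eta$ satisfies
$$\sum_{x\in\eta}e_{\eta\setminus x}(x)\le\langle\mathbf 1_\eta,(Q/b)^M\mathbf 1_\eta\rangle\le j\big((\beta/b)^M+b^{-M}\delta\big).$$
Sum (18) over all sections using (14), and apply (17) and (12). The result is
$$\sum_g\langle g,Qg\rangle+\sum_{\mathbf x}f(\mathbf x)^2W(\eta)\le j(b+3\kappa)=j(\beta+\alpha^2/2).$$
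By (4) and (15),
$$\alpha\langle f,\Delta f\rangle\ge j(1-e^{-\alpha}-\alpha^2/2)\ge j\alpha(1-\alpha).\qquad\blacksquare$$

## 7. An initial smoothing estimate

For the interchange process, the levels above $\delta n$ can initially have squared norm of order $n!$. The constant in Theorem 3(a) is too weak to remove this by the cutoff time. The next lemma removes almost all of it in negligible time. Its proof combines network reduction with the entropy chain rule in a random order; a random exposure of this kind is also used in [7].

**Lemma 7.** *Suppose that $\gamma=1$, $n\to\infty$ and $t_\infty=o(\log n)$. Fix $\rho\in(0,1/2)$. For large $n$ and all $t\ge\rho\log n$, the density $h_t$ of $\mathrm{IP}(n)$ from any initial state satisfies $\|h_t\|_\pi^2\le n^{4\rho n}$.*

**Proof.** Write $H$ for Shannon entropy.

*Step 1: one particle.* We show that there are numbers $\kappa_n\to0$ with the following property for large $n$. If $|U|\ge\rho n$ and $p$ is a probability vector on $U$, then
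$$H(p)\ge(1-2\rho-\kappa_n\mathcal E)\log n,\qquad\text{where }\mathcal E=\langle\sqrt p,L_{w^U}\sqrt p\rangle.\tag{19}$$

Put $u=\max(1,t_\infty)$ and $\Lambda=\rho\log n/(2u)$, so that $\Lambda\to\infty$. Let $\Pi$ be the spectral projection of $L$ onto $[0,\Lambda]$. Then
$$\Pi(x,x)\le e^{\Lambda u}P_u(x,x)\le2n^{\rho/2-1}.$$

Let $G$ be the minimizing extension of $\sqrt p$ in (3), and let $c$ be its mean. The spectral gap gives $\|G-c\|^2\le\mathcal E$. Restricting to $U$ gives $|c|\sqrt{|U|}\le1+\sqrt{\mathcal E}$. Hence $\|G\|^2\le3(1+\mathcal E)/\rho$.

The set $S=\{p>n^{\rho-1}\}$ has at most $n^{1-\rho}$ points. So
$$p(S)\le2\|G-\Pi G\|^2+2|S|\max_x\Pi(x,x)\,\|G\|^2\le\kappa_n(1+\mathcal E),$$
with $\kappa_n=2/\Lambda+12n^{-\rho/2}/\rho$. Also $H(p)\ge(1-p(S))(1-\rho)\log n$. This proves (19) once $\kappa_n\le\rho$.

*Step 2: all particles.* Let $f\ge0$ be a function on $\Omega_n$ with $\|f\|=1$. We claim that
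$$H(f^2)\ge\Big((1-3\rho)n-\frac{2\kappa_n}\rho\langle f,\Delta f\rangle\Big)\log n.\tag{20}$$

Sample a configuration from $f^2$, and let $\omega(x)$ be the label at $x$. Reveal the vertices in an independent uniformly random order. With $U_m$ a uniform $m$-subset of $V$, the chain rule gives
$$H(f^2)=\sum_{m=1}^n\mathbb E\Big[\frac1m\sum_{x\in U_m}H\big(\omega(x)\,\big|\,\omega|_{V\setminus U_m}\big)\Big].\tag{21}$$

Fix a set $U$ of size $m>\rho n$. Let $z$ be a value of $\omega|_{V\setminus U}$, with probability $q_z>0$. For each of the $m$ labels $i$ missing from $z$, put $p_{z,i}(x)=\mathbb P(\omega(x)=i\mid z)$. This is a probability vector on $U$, and
$$\sum_{x\in U}H\big(\omega(x)\,\big|\,\omega|_{V\setminus U}\big)=\sum_{z,i}q_zH(p_{z,i}).$$

For $x,y\in U$, the numbers $\sqrt{q_zp_{z,i}(x)}$ and $\sqrt{q_zp_{z,i}(y)}$ are the norms of $f$ and of $\tau_{xy}f$ on the event $\{\omega|_{V\setminus U}=z,\ \omega(x)=i\}$. These events are disjoint as $(z,i)$ varies. By the triangle inequality,
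$$\sum_{z,i}q_z\Big(\sqrt{p_{z,i}(x)}-\sqrt{p_{z,i}(y)}\Big)^2\le\|f-\tau_{xy}f\|^2 .$$
Multiply by $w^U_{xy}$, sum over pairs and use (3):
$$\sum_{z,i}q_z\langle\sqrt{p_{z,i}},L_{w^U}\sqrt{p_{z,i}}\rangle\le2\langle f,\Delta f\rangle .$$

By (19), the $m$th term of (21) is thus at least $(1-2\rho-2\kappa_n\langle f,\Delta f\rangle/m)\log n$. Sum over $m>\rho n$ and discard the other terms, which are nonnegative. This gives (20).

*Step 3: a Nash argument.* Let $\mu_t$ be the law of the process. Put $f=\mu_t/\|\mu_t\|$ and $y(t)=\log(n^n\|\mu_t\|^2)$. Then
$$y(0)=n\log n,\qquad y'=-2\langle f,\Delta f\rangle,\qquad\|h_t\|_\pi^2\le e^{y(t)}.$$
Jensen's inequality gives $H(f^2)\le2\log\sum f=n\log n-y$. So (20) yields
$$y\le3\rho n\log n-\frac{\kappa_n\log n}\rho\,y' .$$
By Grönwall's inequality,
$$y(t)\le\big(3\rho+e^{-\rho t/(\kappa_n\log n)}\big)\,n\log n .$$
For $t\ge\rho\log n$, the exponential is at most $e^{-\rho^2/\kappa_n}$, which tends to $0$. ∎

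## 8. Proof of Theorem 4

Rescale time so that $\gamma=1$. For the upper bounds, fix $\alpha\in(0,1)$ and take $\delta$ from Theorem 3(b). Put $c_\alpha=\frac{1+\alpha}{2(1-\alpha)}$, which decreases to $\frac12$ as $\alpha\downarrow0$.

**Upper bound in (a).** By particle–hole symmetry, assume $k\le n/2$. Let $h$ be the density of a point mass. Since $\mathrm{Sym}(V)$ acts transitively on $k$-subsets, the projection onto level $j$ has constant diagonal. So $\|h^{(j)}\|_\pi^2=\dim S^{(n-j,j)}\le\binom nj$ for $j\le k$. At $t=c_\alpha\log n$, Theorem 3 gives
$$\|e^{-t\Delta}h-1\|_\pi^2\le\sum_{j=1}^k\binom nje^{-2t\gamma_j}\le\sum_{j\ge1}n^{-\alpha j}+2^nn^{-\delta n/800}\longrightarrow0 .$$

**Upper bound in (b).** Let $h$ be the density of $\mathrm{IP}(k)$ at time $t_0=\alpha\log k$, from any initial state. Eventually $t_0\ge t_\infty$, so all entries of $P_{t_0}$ are at most $2/n$. Applying (F2) to the $i=|I|$ particles in $I$ alone gives
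$$h_I\le n^i(2i/n)^i=(2i)^i .$$

Run the process for a further time $t=c_\alpha\log k$. Theorem 3(b) and Lemma 6, with $\theta=k^{-1-\alpha}$, give
$$\sum_{1\le j\le\delta n}\|e^{-t\Delta}h^{(j)}\|_\pi^2\le\sum_{i\ge1}\binom ki(2i\theta)^i\le\sum_{i\ge1}(2ek^{-\alpha})^i\longrightarrow0 .$$

Levels $j>\delta n$ occur only when $k>\delta n$, and then $k\ge\sqrt n$ for large $n$. Put $\rho=\min(\alpha/2,\delta/10^4)$, so that $t_0\ge\rho\log n$. The density $h$ is a marginal of the density of $\mathrm{IP}(n)$. So Lemma 7 gives $\|h\|_\pi^2\le n^{4\rho n}$. By Theorem 3(a),
$$\sum_{j>\delta n}\|e^{-t\Delta}h^{(j)}\|_\pi^2\le n^{4\rho n}k^{-\delta n/800}\le n^{(4\rho-\delta/1600)n}\longrightarrow0 .$$

The $L^2$ distance therefore tends to $0$ at time $(\alpha+c_\alpha)\log k$. Since $\alpha$ is arbitrary, this proves the upper bound for $\mathrm{IP}(k)$, and by projection for $\mathrm{EX}(k)$.

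**Lower bounds.** We use Wilson's method [17], as in [9]. Let $k\le n/2$. Take $\varphi$ with $L\varphi=\varphi$ and $\max|\varphi|=1$, and put $\chi=\frac1n\sum_x|\varphi(x)|$. After a change of sign, at least $n/2$ entries of $\varphi$ are nonnegative.

Let $\Psi(\eta)=\sum_{x\in\eta}\varphi(x)$, and start $\mathrm{EX}(k)$ on the $k$ largest entries of $\varphi$. Then
$$\mathbb E\Psi(\eta_t)=e^{-t}\Psi(\eta_0)\ge e^{-t}k\chi/2,$$
while the equilibrium mean is $0$. Splitting $\varphi$ into its positive and negative parts and using (F2) gives $\operatorname{Var}\Psi(\eta_t)\le2k$. Letting $t\to\infty$ gives the same bound in equilibrium. By Chebyshev's inequality, the distance to equilibrium at time $t$ is at least
$$1-\frac{64e^{2t}}{k\chi^2}.\tag{22}$$

In (a), take a standard Gaussian vector in the eigenspace of $L$ for the eigenvalue $1$. By vertex-transitivity its entries have a common variance, which we scale to $1$. Its mean absolute entry has expectation $\sqrt{2/\pi}$, and its largest absolute entry has expectation at most $\sqrt{2\log2n}$. So some $\varphi$ has $\chi^2\ge1/(\pi\log2n)$. Since $k=n^{1-o(1)}$, (22) gives the lower bound.

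In (b), we have $e^{-t_\infty}|\varphi(x)|=|P_{t_\infty}\varphi(x)|\le2\chi$ for all $x$. So $\chi\ge e^{-t_\infty}/2=k^{-o(1)}$, and (22) gives the lower bound for $\mathrm{EX}(k)$. For $\mathrm{IP}(k)$, project onto $\mathrm{EX}(k')$ with $k'=\min(k,\lfloor n/2\rfloor)\ge k/3$. ∎

## 9. What remains open

Oliveira also asked whether $T_{\mathrm{IP}(n)}(\varepsilon)\le T_{\mathrm{RW}(n)}(\varepsilon)$ holds with constant exactly $1$. We do not prove this. However, (11) and $e^{-\gamma s}\le2d_1(s)$ show that $T_{\mathrm{RW}(k)}(\varepsilon)\ge\frac12t_{\rm rel}\log(3k/32)$ for $\varepsilon\le1/4$. So Theorem 4 gives the constant $1+o(1)$ in two settings: for $\mathrm{IP}(k)$ under the hypothesis of (b), and for $\mathrm{EX}(k)$ with $k=n^{1-o(1)}$ on all graphs.

For $\mathrm{IP}(n)$ on expanders, Theorem 2 gives the bound $O(t_{\rm rel}\log n)$, but cutoff remains open. For background on mixing times and cutoff, see [4, 13].
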